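\documentclass[12pt,fleqn]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MA}{\mathrm{MA}(\kappa)}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}

\title[The lifting property for uncountable free groups]{Almost positive definite functions and the lifting property for uncountable free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the full $C^*$-algebra of a free group has the lifting property if and only if the rank of the group is at most $\aleph_1$, and that the property fails for every group of cardinality at least $\aleph_2$. Under $\MA$, unital completely positive maps on the $C^*$-algebra of the free group of rank $\kappa$ can still be lifted modulo every separable ideal. For rank $\aleph_2$ and maps into the Calkin algebra, the existence of liftings is independent of ZFC.
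\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A function $\psi$ from a group $G$ into a unital $C^*$-algebra $B$ will be called \emph{positive definite} if $\psi(e)=1$ and the matrix $(\psi(g_i^{-1}g_j))_{i,j}$ is positive for all $g_1,\dots,g_n\in G$. Let $J$ be a closed ideal of $B$ and let $q:B\to B/J$ be the quotient map. We call $\chi:G\to B$ \emph{almost positive definite} if $q\chi$ is positive definite. The obvious examples are obtained by adding an element of $J$ to each value of a positive definite function.

\begin{definition}
A function $\psi:G\to B$ is an \emph{adjustment} of $\chi:G\to B$ if $\psi(g)-\chi(g)\in J$ for every $g\in G$.
\end{definition}

Here is a less obvious example, with $B=\ell_\infty$ and $J=c_0$. Let $\bF_S$ be the free group on a set $S$. Take reflexive and symmetric relations $R_k$ on $S$, $k\in\omega$, such that on each finite subset of $S$ all but finitely many of them are equivalence relations. Put $\chi(g)(k)=1$ if $R_k$ is an equivalence relation on the letters of $g$ and $g$ becomes trivial once equivalent letters are identified, and put $\chi(g)(k)=0$ otherwise. If $T\sub S$ is finite and $k$ is large, the $k$-th coordinate of $\chi$ agrees on $\bF_T$ with the characteristic function of a subgroup. Hence $\chi$ is almost positive definite, but it is not clear that the failures of transitivity can all be repaired at once.

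Avil\'es and Korpalski \cite{AK24} met a similar difficulty with almost chains of subsets of $\omega$. Their idea was to force with adjustments of finite subfamilies. This forcing is ccc because two suitable members of a $\Delta$-system can be merged, provided that a bounded number of oscillations is tolerated. We apply their method to free groups, where the merging can be done with an arbitrarily small error.

\begin{theorem} \label{thm:MA}
Assume $\MA$. If the ideal $J$ is separable, then every almost positive definite function $\bF_\kappa\to B$ has a positive definite adjustment.
\end{theorem}

The lemmas that merge two pieces also allow a recursion of length $\omega_1$, for arbitrary $J$ and without additional axioms. Three pieces cannot always be merged, and this becomes an obstruction at $\aleph_2$. Together these facts give our main result.

\begin{theorem} \label{thm:LP}
The algebra $C^*(\bF_\kappa)$ has the lifting property if and only if $\kappa\leq\aleph_1$. Moreover, $C^*(G)$ fails the lifting property for every discrete group $G$ of cardinality at least $\aleph_2$.
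\end{theorem}

The terms used here are the following. We write $C^*(G)$ for the full $C^*$-algebra of $G$. A unital $C^*$-algebra $A$ has the \emph{lifting property} if every unital completely positive map $\varphi:A\to B/J$, for any unital $B$ and any $J$, is of the form $q\psi$ for a unital completely positive map $\psi:A\to B$. By Naimark's dilation theorem, unital completely positive maps on $C^*(G)$ correspond, by restriction, to positive definite functions on $G$. So $C^*(G)$ has the lifting property exactly when every almost positive definite function on $G$ has a positive definite adjustment. The \emph{Calkin algebra} is the quotient of the algebra of bounded operators on $\ell_2$ by the separable ideal of compact operators. By Theorem~\ref{thm:MA}, all unital completely positive maps from $C^*(\bF_{\omega_2})$ into it lift under $\mathrm{MA}(\aleph_2)$. This cannot be proved in ZFC:

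\begin{theorem} \label{thm:Calkin}
In some ccc forcing extension there is a unital completely positive map from $C^*(\bF_{\omega_2})$ into the Calkin algebra that has no unital completely positive lifting.
\end{theorem}

Kirchberg \cite{Ki94} proved that $C^*(\bF_\kappa)$ has the lifting property when $\kappa$ is countable. It follows that the local lifting property holds for all $\kappa$. The question whether the lifting property itself holds for uncountable $\kappa$ goes back to this theorem, cf.\ \cite[Section 3]{Oz04} and \cite[Chapter 9]{Pi20}. As far as we know it was open for every uncountable $\kappa$, and Theorem~\ref{thm:LP} answers it for all of them.

The closest earlier result is commutative. Ditor and Haydon \cite{DH76} showed that the space of probability measures on a compact space $K$ is an absolute retract exactly when $K$ is a Dugundji space of weight at most $\aleph_1$. This contains the second assertion of Theorem~\ref{thm:LP} for abelian groups. Our proof of that assertion follows their point of view and does not depend on the method of \cite{AK24}. Martin's Axiom was used to produce extension operators already in \cite{MP18}, and to produce embeddings into the Calkin algebra in \cite{FKV21}. We do not know whether any unital $C^*$-algebra of density greater than $\aleph_1$ has the lifting property.

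We prove the two lemmas on adjustments and Theorem~\ref{thm:MA} in Section~\ref{sec:adjust}. Theorem~\ref{thm:LP} is obtained in Section~\ref{sec:LP}, and Theorem~\ref{thm:Calkin} in Section~\ref{sec:Calkin}.

\section{Positive definite adjustments} \label{sec:adjust}

By a \emph{lifting} of a positive definite function $\varphi:G\to B/J$ we mean a positive definite function $\psi:G\to B$ with $q\psi=\varphi$. Positive definite functions take values in the unit ball and are closed under pointwise limits. If $R\sub S$, each positive definite function on $\bF_R$ extends to one on $\bF_S$: compose it with the homomorphism that fixes $R$ and sends $S\sm R$ to $e$. We start from Kirchberg's theorem \cite{Ki94}, see also \cite[Theorem 13.1.3]{BO08}.

\begin{lemma} \label{lem:Kirchberg}
If $S$ is countable, then every positive definite function $\bF_S\to B/J$ has a lifting.
\end{lemma}

Recall from \cite{Ar77} that an ideal $J$ of a $C^*$-algebra $B$ has a \emph{quasicentral} approximate unit $(e_\lambda)$, that is, one with $0\leq e_\lambda\leq1$ and $\|e_\lambda b-be_\lambda\|\to0$ for all $b\in B$. It can be taken to be a sequence if $B$ is separable. The next lemma is Arveson's patching argument from the same paper.

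\begin{lemma} \label{lem:patch}
Let $S$ be countable and let $\theta:\bF_S\to B$ and $\varphi:\bF_S\to B/J$ be positive definite. Then there are liftings $\psi^k$ of $\varphi$ such that
\[\limsup_k\|\psi^k(g)-\theta(g)\|\leq\|\varphi(g)-q\theta(g)\|\quad\text{for all } g\in\bF_S.\]
\end{lemma}

\begin{proof}
Take a lifting $\psi$ of $\varphi$ by Lemma~\ref{lem:Kirchberg}. Let $B_0$ be the separable $C^*$-algebra generated by the values of $\psi$ and $\theta$, and let $(e_k)$ be a quasicentral approximate unit of the ideal $J\cap B_0$ of $B_0$. The functions
\[\psi^k(g)=e_k^{1/2}\theta(g)e_k^{1/2}+(1-e_k)^{1/2}\psi(g)(1-e_k)^{1/2}\]
are liftings of $\varphi$. By quasicentrality, the difference between $\psi^k(g)-\theta(g)$ and $(1-e_k)(\psi(g)-\theta(g))$ tends to $0$. It remains to use that $\|(1-e_k)b\|\to\|qb\|$ for $b\in B_0$.
\end{proof}

Now we merge two positive definite functions. When they take values in the algebra of all operators on a Hilbert space and agree exactly on the common subgroup, they have a common extension, see \cite{Bo91,DK19}. We need to stay inside a given algebra, and our functions agree only modulo an ideal. We therefore work with Hilbert modules, and we replace an orthogonal projection, which may not exist, by a quasicentral approximate unit, as is done in the absorption theorems of \cite{Ar77,Ka80}.

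For a Hilbert module $E$ over a unital $C^*$-algebra $D$, let $\cL(E)$ be the algebra of adjointable operators. Its ideal $\cK(E)$ is the closed span of the operators $\Theta_{x,y}:z\mapsto x\langle y,z\rangle$. We use three standard facts, cf.\ \cite{La95}.
\begin{enumerate}
\item A function $\psi:G\to D$ is positive definite if and only if $\psi(g)=\langle\xi,u(g)\xi\rangle$ for a unitary representation $u$ of $G$ on a Hilbert $D$-module and a vector $\xi$ with $\langle\xi,\xi\rangle=1$.
\item If $I$ is an ideal of $D$ with quotient map $q$, then $\bar E=E/EI$ is a Hilbert $D/I$-module with $\langle\bar x,\bar y\rangle=q\langle x,y\rangle$. The induced $*$-homomorphism $T\mapsto\bar T$ from $\cL(E)$ to $\cL(\bar E)$ maps $\cK(E)$ onto $\cK(\bar E)$.
\item If $N$ is a closed submodule of $E$, then restriction to $N$ is a $*$-isomorphism from the closed span of $\{\Theta_{x,y}:x,y\in N\}$ in $\cK(E)$ onto $\cK(N)$. Indeed, the elements of this $C^*$-algebra have their range in $N$, so $TT^*=0$ if $T$ is one of them and vanishes on $N$.
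\end{enumerate}

\begin{lemma} \label{lem:merge}
Let $I$ be an ideal of a unital $C^*$-algebra $D$, with quotient map $q$. Let $\psi_i:\bF_{S_i}\to D$, $i=1,2$, be positive definite functions such that $q\psi_1=q\psi_2$ on $\bF_R$, where $R=S_1\cap S_2$. Then for every finite $F\sub\bF_{S_1}$ and every $\eps>0$ there is a positive definite extension $\theta:\bF_{S_1\cup S_2}\to D$ of $\psi_2$ such that $\|q\theta(g)-q\psi_1(g)\|<\eps$ for $g\in F$.
\end{lemma}

\begin{proof}
Write $\psi_i(g)=\langle\xi_i,u_i(g)\xi_i\rangle$, where $u_i$ acts on a module $E_i$. Extend $u_i$ to $\bF_{S_1\cup S_2}$ by letting the generators outside $S_i$ act as the identity. Put $E=E_1\oplus E_2$ and $u=u_1\oplus u_2$, and regard $\xi_1,\xi_2$ as vectors of $E$. We look for unitaries on $E$ that, modulo $I$, almost take $\xi_2$ to $\xi_1$ and almost commute with $u(s)$ for $s\in R$.

Let $M_i\sub\bar E_i$ be the closed submodule generated by $\{\bar u(g)\bar\xi_i:g\in\bF_R\}$. Since $q\psi_1=q\psi_2$ on $\bF_R$, there is a unitary $\iota:M_2\to M_1$ with $\iota(\bar u(g)\bar\xi_2)=\bar u(g)\bar\xi_1$ for all $g\in\bF_R$. The submodule $N=M_1\oplus M_2$ of $\bar E$ is invariant under $\bar u(\bF_R)$, and the operator
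\[w=\begin{pmatrix}0&\iota\\-\iota^{-1}&0\end{pmatrix}\in\cL(N)\]
commutes with the action of $\bF_R$ on $N$. It satisfies $w^*=-w$, $w^2=-1$ and $w\bar\xi_2=\bar\xi_1$. In particular $\exp(\frac\pi2w)=w$.

Take a quasicentral approximate unit $(e_\lambda)$ of the ideal $\cK(N)$ of $\cL(N)$, and put $h_\lambda=\frac12(e_\lambda w+we_\lambda)$. These are skew-adjoint contractions in $\cK(N)$, and $h_\lambda x\to wx$ for every $x\in N$. Expanding the exponential as a power series, we get
\[\exp(\tfrac\pi2h_\lambda)\bar\xi_2\longrightarrow\exp(\tfrac\pi2w)\bar\xi_2=\bar\xi_1.\]
Using (3), regard $\cK(N)$ as a subalgebra of $\cK(\bar E)$. For $s\in R$ we have $\bar u(s)\Theta_{x,y}\bar u(s)^*=\Theta_{\bar u(s)x,\bar u(s)y}$, so this subalgebra is invariant under conjugation by $\bar u(s)$. Therefore the norm of $\bar u(s)h_\lambda\bar u(s)^*-h_\lambda$ in $\cL(\bar E)$ can be computed on $N$, and it tends to $0$ by quasicentrality.

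By (2) there are skew-adjoint operators $k_\lambda\in\cK(E)$ with $\bar k_\lambda=h_\lambda$. The unitaries $U_\lambda=\exp(\frac\pi2k_\lambda)$ satisfy
\[\bar U_\lambda\bar\xi_2\to\bar\xi_1\quad\text{and}\quad\|\bar U_\lambda^*\bar u(s)\bar U_\lambda-\bar u(s)\|\to0\ \text{ for } s\in R.\]
As the group is free, we can define a unitary representation $v_\lambda$ of $\bF_{S_1\cup S_2}$ on $E$ by
\[v_\lambda(s)=\begin{cases}u(s)&\text{if } s\in S_2,\\ U_\lambda^*u(s)U_\lambda&\text{if } s\in S_1\sm S_2.\end{cases}\]
Then $\theta_\lambda(g)=\langle\xi_2,v_\lambda(g)\xi_2\rangle$ is a positive definite extension of $\psi_2$. We have $\|\bar v_\lambda(g)-\bar U_\lambda^*\bar u(g)\bar U_\lambda\|\to0$ for every $g\in S_1$, hence for every $g\in\bF_{S_1}$. For such $g$ it follows that
\[\lim_\lambda q\theta_\lambda(g)=\lim_\lambda\langle\bar U_\lambda\bar\xi_2,\bar u(g)\bar U_\lambda\bar\xi_2\rangle=\langle\bar\xi_1,\bar u(g)\bar\xi_1\rangle=q\psi_1(g).\]
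So $\theta=\theta_\lambda$ works for $\lambda$ large enough.
\end{proof}

\begin{corollary} \label{cor:merge}
Let $\psi_i^k:\bF_{S_i}\to B$, for $i=1,2$ and $k\in\omega$, be positive definite functions such that $\|\psi_1^k(g)-\psi_2^k(g)\|\to0$ for all $g\in\bF_{S_1\cap S_2}$. Let $F\sub\bF_{S_1}$ be finite and $\eps>0$. Then, for all but finitely many $k$, the function $\psi_2^k$ has a positive definite extension $\theta^k:\bF_{S_1\cup S_2}\to B$ with $\|\theta^k(g)-\psi_1^k(g)\|<\eps$ for $g\in F$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:merge} to $D=\ell_\infty(B)$, $I=c_0(B)$ and $\psi_i=(\psi_i^k)_k$. The quotient norm is the upper limit of the norms of the coordinates.
\end{proof}

We turn to the proof of Theorem~\ref{thm:MA}. Suppose that $J$ is separable and that $\varphi:\bF_\kappa\to B/J$ is positive definite. We have to find a lifting of $\varphi$. For a finite set $S\sub\kappa$, let $L_S$ be the set of all liftings of $\varphi|_{\bF_S}$, with the topology of pointwise convergence in norm. It is nonempty by Lemma~\ref{lem:Kirchberg}. Any two of its elements differ by a function from the countable set $\bF_S$ into $J$, so $L_S$ is separable and metrizable. This is the only place where the separability of $J$ is needed. With greater meaning stronger, our partial order is
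\begin{align*}
&\bP=\{(S,U): S\sub\kappa\text{ is finite},\ U\sub L_S\text{ is open and nonempty}\},\\
&(S,U)\leq(T,V)\iff S\sub T\text{ and }\psi|_{\bF_S}\in U\text{ for all }\psi\in V.
\end{align*}
Restriction maps are continuous, so $(S,U)$ and $(S',U')$ are compatible as soon as some element of $L_{S\cup S'}$ has one restriction in $U$ and the other in $U'$. There are two things to check:
\begin{enumerate}[a)]
\item $\bP$ has no uncountable antichain;
\item a filter that meets $\kappa$ suitable dense sets determines a lifting of $\varphi$.
\end{enumerate}

a) Let $(S_\alpha,U_\alpha)$, $\alpha<\omega_1$, be conditions and pick $\psi_\alpha\in U_\alpha$. After thinning out, the sets $S_\alpha$ have the same size and form a $\Delta$-system with root $R$. Since $L_R$ is separable and metrizable, there are distinct indices $\beta,\alpha_0,\alpha_1,\dots$ such that $\psi_{\alpha_k}\to\psi_\beta$ pointwise on $\bF_R$. Choose a finite set $F\sub\bF_{S_\beta}$ and $\eps>0$ such that $U_\beta$ contains every element of $L_{S_\beta}$ that is within $2\eps$ of $\psi_\beta$ on $F$.

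Identify each $S_{\alpha_k}$ with $S_{\alpha_0}$ through a bijection that fixes $R$, and apply Corollary~\ref{cor:merge} to $\psi_1^k=\psi_\beta$ and $\psi_2^k=\psi_{\alpha_k}$. Undoing the identification, we obtain an index $\alpha=\alpha_k$ and a positive definite function $\theta$ on $\bF_{S_\alpha\cup S_\beta}$ such that
\[\theta|_{\bF_{S_\alpha}}=\psi_\alpha\quad\text{and}\quad\|\theta(g)-\psi_\beta(g)\|<\eps\ \text{ for } g\in F.\]
The function $\theta$ need not be a lifting, since we know nothing about its values on mixed words. However, $q\theta=\varphi$ on $\bF_{S_\alpha}$ and $\|q\theta(g)-\varphi(g)\|<\eps$ on $F$. Lemma~\ref{lem:patch} gives a sequence in $L_{S_\alpha\cup S_\beta}$ that converges to $\psi_\alpha$ pointwise on $\bF_{S_\alpha}$ and is eventually within $\eps$ of $\theta$ on $F$. A late enough term of it has one restriction in $U_\alpha$ and the other in $U_\beta$. Thus the two conditions are compatible.\\

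b) Given $(S,U)\in\bP$ and $g\in\bF_S$, write $U(g)=\{\psi(g):\psi\in U\}$. For $g\in\bF_\kappa$ and $n\geq1$ consider
\[\cD_{g,n}=\{(S,U)\in\bP: g\in\bF_S\text{ and }\operatorname{diam}U(g)<1/n\}.\]
To see that this set is dense, take $(S,U)\in\bP$, $\psi\in U$ and a finite $T\supseteq S$ with $g\in\bF_T$. Extend $\psi$ to a positive definite function $\theta$ on $\bF_T$. As $q\theta=\varphi$ on $\bF_S$, Lemma~\ref{lem:patch} yields $\psi'\in L_T$ whose restriction to $\bF_S$ lies in $U$. If $V$ is a small enough open neighbourhood of $\psi'$, then $(T,V)$ extends $(S,U)$ and belongs to $\cD_{g,n}$.

By a) and $\MA$, some filter $\cG\sub\bP$ meets all the sets $\cD_{g,n}$. For each $g$, the sets $U(g)$ with $(S,U)\in\cG$ and $g\in\bF_S$ form a Cauchy filter base in $B$. Let $\Psi(g)$ be its limit. Given a finite $F\sub\bF_\kappa$ and $n\geq1$, there is $(S,U)\in\cG$ that belongs to $\cD_{g,n}$ for all $g\in F$. Every $\psi\in U$ is then within $1/n$ of $\Psi$ on $F$. So on each finite set $\Psi$ is a limit of liftings, which shows that $\Psi$ is positive definite and $q\Psi=\varphi$. Theorem~\ref{thm:MA} is proved.

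\section{The lifting property for uncountable groups} \label{sec:LP}

The positive part of Theorem~\ref{thm:LP} rests on a relative version of Lemma~\ref{lem:Kirchberg}. The ideal $J$ is now arbitrary.

\begin{proposition} \label{prop:relative}
Let $R\sub S$ be countable sets and let $\varphi:\bF_S\to B/J$ be positive definite. Then every lifting $\rho$ of $\varphi|_{\bF_R}$ extends to a lifting of $\varphi$.
\end{proposition}

\begin{proof}
Write $\bF_S$ as the union of finite sets $\{e\}=F_0\sub F_1\sub\cdots$. We construct positive definite extensions $\theta_n:\bF_S\to B$ of $\rho$ such that
\[\|q\theta_n(g)-\varphi(g)\|<2^{-n}\quad\text{and}\quad\|\theta_{n+1}(g)-\theta_n(g)\|<2^{-n}\quad\text{for } g\in F_n.\]
Their pointwise limit will be the required lifting.

Let $\theta_0$ be any positive definite extension of $\rho$. Given $\theta_n$, choose $0<\eps<2^{-n-1}$ such that $\|q\theta_n(g)-\varphi(g)\|+\eps<2^{-n}$ for $g\in F_n$. Let $\psi^k$ be the liftings of $\varphi$ that Lemma~\ref{lem:patch} associates to $\theta_n$. Since $q\theta_n=\varphi$ on $\bF_R$, they converge to $\rho$ pointwise on $\bF_R$. So Corollary~\ref{cor:merge} applies with $S_1=S$, $S_2=R$, $\psi_1^k=\psi^k$ and $\psi_2^k=\rho$. For large $k$ it gives a positive definite extension $\theta^k$ of $\rho$ that is within $\eps$ of $\psi^k$ on $F_{n+1}$. Then $\|q\theta^k(g)-\varphi(g)\|<2^{-n-1}$ for $g\in F_{n+1}$, while
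\[\limsup_k\|\theta^k(g)-\theta_n(g)\|\leq\eps+\|q\theta_n(g)-\varphi(g)\|<2^{-n}\quad\text{for } g\in F_n.\]
We take $\theta_{n+1}=\theta^k$ for $k$ large enough.
\end{proof}

Now let $\varphi:\bF_{\omega_1}\to B/J$ be positive definite. By recursion on $\alpha\leq\omega_1$ we define liftings $\psi_\alpha$ of $\varphi|_{\bF_\alpha}$ that extend one another, starting from the trivial group. At successor steps we use Proposition~\ref{prop:relative}. At limit steps we take the union, which is positive definite because this is a condition on finite sets. Then $\psi_{\omega_1}$ is a lifting of $\varphi$. Hence $C^*(\bF_{\omega_1})$ has the lifting property, and countable ranks are covered by Lemma~\ref{lem:Kirchberg}.\\

For the rest of the section $G$ is a group of cardinality at least $\aleph_2$. Let $Y$ be the compact space of all functions from $G$ into the closed unit disc, and let $P\sub Y$ be the closed set of positive definite functions. The second assertion of Theorem~\ref{thm:LP} will follow from the next proposition. The successive choices in its proof are patterned on Kuratowski's free set theorem \cite{Ku51}.

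\begin{proposition} \label{prop:retract}
There is no continuous retraction of $Y$ onto $P$.
\end{proposition}

\begin{proof}
Suppose that $r:Y\to P$ is one. If $p\in P$ is given by $p(g)=\langle\xi,\sigma(g)\xi\rangle$ for a unitary representation $\sigma$ on a Hilbert space, and $s,t\in G^8$, put
\[Q_{s,t}(p)=\Big\|\frac18\sum_{i=1}^8\sigma(s_i)\xi-\frac18\sum_{i=1}^8\sigma(t_i)\xi\Big\|^2.\]
This is a fixed linear combination of finitely many values of $p$. For all $s,t,u\in G^8$ we have
\begin{equation} \label{eq:triangle}
Q_{s,u}\leq2Q_{s,t}+2Q_{t,u}.
\end{equation}
As $Q_{s,t}\circ r$ is uniformly continuous, there is a finite set $D(s,t)\sub G$ such that
\begin{equation} \label{eq:support}
|Q_{s,t}(r(y))-Q_{s,t}(p)|<\tfrac1{10}
\end{equation}
whenever $y\in Y$ and $p\in P$ agree on $D(s,t)$.

Call a subgroup $M$ \emph{closed} if $D(s,t)\sub M$ for all $s,t\in M^8$. Every infinite subset of $G$ is contained in a closed subgroup of the same cardinality, and increasing unions of closed subgroups are closed. Say that $s\in G^8$ is \emph{spread over} a subgroup $M$ if the cosets $M,s_1M,\dots,s_8M$ are distinct. We make the following choices, in this order.
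\begin{enumerate}
\item Take a closed subgroup $L$ of cardinality $\aleph_1$. It has infinite index, so some $u\in G^8$ is spread over $L$.
\item Take countable closed subgroups $N_0\sub N_1\sub\cdots$ such that $u\in N_0^8$ and each $N_{j+1}\cap L$ contains the entries of a tuple spread over $N_j\cap L$. This is possible because countable subgroups of $L$ have infinite index in $L$. Put $N=\bigcup_jN_j$ and $H=N\cap L$.
\item Take $t\in L^8$ spread over $H$.
\item Take $j$ such that $D(t,u)\cap N\sub N_j$. Put $K=N_j$ and $H_0=K\cap L=K\cap H$.
\item Using (2), take $s\in H^8$ spread over $H_0$. It is then spread over $K$ as well.
\end{enumerate}

The characteristic function $1_M$ of a subgroup $M$ belongs to $P$, as it is given by the vector $\delta_M\in\ell_2(G/M)$. Consider the following two elements of $P$:
\[a=\tfrac12(1_G+1_{H_0}),\qquad b=\tfrac12(1_H+1_K).\]
They agree on $H\cup K$, because $H\cap K=H_0$.\\

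Claim 1. $Q_{s,t}(a)=Q_{t,u}(a)=\frac18$ and $Q_{s,u}(b)=\frac98$.

The entries of $s$, $t$ and $u$ lie in $H$, $L\sm H$ and $G\sm L$ respectively, and each of the three tuples is spread over $H_0$. So the $24$ entries lie in distinct cosets of $H_0$, and $Q_{s,t}(1_{H_0})=Q_{t,u}(1_{H_0})=\frac14$. Both forms vanish at $1_G$, which gives the values at $a$. Since $s\in H^8$ and $u$ is spread over $H$, we have $Q_{s,u}(1_H)=1+\frac18$. Since $u\in K^8$ and $s$ is spread over $K$, also $Q_{s,u}(1_K)=1+\frac18$.\\

Claim 2. Some $y\in Y$ agrees with $b$ on $D(s,u)$ and with $a$ on $D(s,t)\cup D(t,u)$.

The subgroups $N$ and $L$ are closed, so $D(s,u)\sub N$ and $D(s,t)\sub L$. Hence $D(s,u)\cap D(s,t)\sub H$, and $D(s,u)\cap D(t,u)\sub K$ by (4). As $a=b$ on $H\cup K$, we can put $y=b$ on $D(s,u)$ and $y=a$ elsewhere.\\

We evaluate \eqref{eq:triangle} at $r(y)$. By \eqref{eq:support} and the two claims,
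\[\tfrac98-\tfrac1{10}<Q_{s,u}(r(y))\leq2Q_{s,t}(r(y))+2Q_{t,u}(r(y))<4\left(\tfrac18+\tfrac1{10}\right)=\tfrac9{10},\]
which is false.
\end{proof}

To finish, let $B=C(Y)$ and let $J$ be the ideal of functions that vanish on $P$, so that $B/J=C(P)$. The function $\varphi:G\to C(P)$ defined by $\varphi(g)(p)=p(g)$ is positive definite. If it had a lifting $\psi:G\to C(Y)$, the formula $r(y)(g)=\psi(g)(y)$ would define a continuous retraction of $Y$ onto $P$. Thus $C^*(G)$ fails the lifting property, and the proof of Theorem~\ref{thm:LP} is complete.

\section{Maps into the Calkin algebra} \label{sec:Calkin}

To prove Theorem~\ref{thm:Calkin} we add a generic instance of the example from the introduction. Let $\bQ$ consist of all triples $p=(S,n,(R_k)_{k<n})$, where $S\sub\omega_2$ is finite, $n\in\omega$, and each $R_k$ is a reflexive and symmetric relation on $S$. We call $S$ the domain and $n$ the length of $p$. A condition $p'=(S',n',(R'_k)_{k<n'})$ extends $p$ if
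\begin{enumerate}[$\bullet$]
\item $S\sub S'$ and $n\leq n'$;
\item $R'_k\cap S^2=R_k$ for $k<n$;
\item $R'_k\cap S^2$ is an equivalence relation on $S$ for $n\leq k<n'$.
\end{enumerate}

Say that two conditions \emph{match} if they have the same length and their relations coincide on the intersection of their domains. In this case the union of the domains and the unions of the corresponding relations give a common extension $p\cup p'$ of the same length. Every uncountable family of conditions has an uncountable subfamily of pairwise matching conditions whose domains form a $\Delta$-system. In particular $\bQ$ is ccc, and it preserves cardinals.

A condition can be extended by adding to its domain a point related only to itself, or by appending the relation of equality. So a generic filter yields relations $R_k$ on $\omega_2$, $k\in\omega$, such that on each finite set all but finitely many of them are equivalence relations.

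\begin{lemma} \label{lem:generic}
In the generic extension, for every function $m:\omega_1\times(\omega_2\sm\omega_1)\to\omega$ there are $x,x'\in\omega_1$, $y,y'\in\omega_2\sm\omega_1$ and $n\in\omega$ such that $n$ bounds the values of $m$ on $\{x,x'\}\times\{y,y'\}$, and
\[(x,y),\ (x',y),\ (x',y')\in R_n,\qquad(x,y')\notin R_n.\]
\end{lemma}

\begin{proof}
Let $p$ force that $\dot m$ is such a function. For each pair $(x,y)$ choose an extension $p_{xy}$ of $p$ that decides $\dot m(x,y)$, has $x$ and $y$ in its domain, and has length at least the decided value.

First fix $y$. Uncountably many of the conditions $p_{xy}$ match and have domains forming a $\Delta$-system. Choosing two of their indices outside the root, we find $x_y\neq x'_y$ such that $p_{x_yy}$ and $p_{x'_yy}$ match, $x'_y$ is not in the domain of the first, and $x_y$ is not in the domain of the second. Let $r_y=p_{x_yy}\cup p_{x'_yy}$.

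There are only $\aleph_1$ possible pairs $(x_y,x'_y)$, so one pair $(x,x')$ occurs for uncountably many $y$. By the same argument as before, among these there are $y\neq y'$ such that $r_y$ and $r_{y'}$ match, $y'$ is not in the domain of $r_y$, and $y$ is not in the domain of $r_{y'}$.

The four conditions $p_{xy}$, $p_{x'y}$, $p_{xy'}$, $p_{x'y'}$ have the same length $n$, and the domain of each meets $\{x,x',y,y'\}$ exactly in its own two indices. Append to $r_y\cup r_{y'}$ one more relation $R_n$, namely the least reflexive and symmetric relation that contains $(x,y)$, $(x',y)$ and $(x',y')$. On each of the four domains, $R_n$ joins at most one pair of distinct points, so it is an equivalence relation there. Therefore the new condition extends all four. It extends $p$ and forces the conclusion.
\end{proof}

Work in the generic extension. Let $\chi:\bF_{\omega_2}\to\ell_\infty$ be the almost positive definite function associated to the relations $R_k$ in the introduction. For $\alpha,\beta\in\omega_2$, the number $\chi(\alpha^{-1}\beta)(k)$ is $1$ if $(\alpha,\beta)\in R_k$, and $0$ otherwise. Regarding $\ell_\infty$ as the algebra of diagonal operators on $\ell_2$, we obtain from $\chi$ a positive definite function $\varphi$ with values in the Calkin algebra.

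Suppose that $\varphi$ has a lifting $\psi$, and let $\psi_k(g)$ be the $k$-th diagonal entry of the operator $\psi(g)$. Each $\psi_k$ is a scalar positive definite function, say $\psi_k(g)=\langle\xi_k,\sigma_k(g)\xi_k\rangle$. Thus
\[d_k(\alpha,\beta)=\|\sigma_k(\alpha)\xi_k-\sigma_k(\beta)\xi_k\|=\big(2-2\operatorname{Re}\psi_k(\alpha^{-1}\beta)\big)^{1/2}\]
is a pseudometric on $\omega_2$. Since $\psi(g)-\chi(g)$ is compact, $\psi_k(g)-\chi(g)(k)$ tends to $0$ for each $g$. Hence for every pair $(\alpha,\beta)$ there is $m(\alpha,\beta)\in\omega$ such that, for $k\geq m(\alpha,\beta)$,
\[d_k(\alpha,\beta)<\tfrac13\ \text{ if }(\alpha,\beta)\in R_k,\qquad d_k(\alpha,\beta)>1\ \text{ if }(\alpha,\beta)\notin R_k.\]
With $x,x',y,y'$ and $n$ as in Lemma~\ref{lem:generic}, we get
\[1<d_n(x,y')\leq d_n(x,y)+d_n(y,x')+d_n(x',y')<1.\]
This contradiction shows that $\varphi$ has no lifting, which proves Theorem~\ref{thm:Calkin}.

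\begin{thebibliography}{99}

\bibitem{Ar77} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{AK24} A. Avil\'es and M. Korpalski, \emph{Barely alternating real almost chains and extension operators for compact lines}, arXiv preprint, 2024.

\bibitem{Bo91} F. Boca, \emph{Free products of completely positive maps and spectral sets}, J. Funct. Anal. \textbf{97} (1991), 251--263.

\bibitem{BO08} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics, vol. 88, American Mathematical Society, 2008.

\bibitem{DK19} K. R. Davidson and E. T. A. Kakariadis, \emph{A proof of Boca's theorem}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{149} (2019), 869--876.

\bibitem{DH76} S. Ditor and R. Haydon, \emph{On absolute retracts, $P(S)$, and complemented subspaces of $C(D^{\omega_1})$}, Studia Math. \textbf{56} (1976), 243--251.

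\bibitem{FKV21} I. Farah, G. Katsimpas and A. Vaccaro, \emph{Embedding $C^*$-algebras into the Calkin algebra}, Int. Math. Res. Not. IMRN (2021), 8188--8224.

\bibitem{Ka80} G. G. Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory \textbf{4} (1980), 133--150.

\bibitem{Ki94} E. Kirchberg, \emph{Commutants of unitaries in UHF algebras and functorial properties of exactness}, J. Reine Angew. Math. \textbf{452} (1994), 39--77.

\bibitem{Ku51} K. Kuratowski, \emph{Sur une caract\'erisation des alephs}, Fund. Math. \textbf{38} (1951), 14--17.

\bibitem{La95} E. C. Lance, \emph{Hilbert $C^*$-modules}, London Mathematical Society Lecture Note Series, vol. 210, Cambridge University Press, 1995.

\bibitem{MP18} W. Marciszewski and G. Plebanek, \emph{Extension operators and twisted sums of $c_0$ and $C(K)$ spaces}, J. Funct. Anal. \textbf{274} (2018), 1491--1529.

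\bibitem{Oz04} N. Ozawa, \emph{About the QWEP conjecture}, Internat. J. Math. \textbf{15} (2004), 501--530.

\bibitem{Pi20} G. Pisier, \emph{Tensor products of $C^*$-algebras and operator spaces: the Connes--Kirchberg problem}, London Mathematical Society Student Texts, vol. 96, Cambridge University Press, 2020.

\end{thebibliography}

\end{document}
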